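\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{pretheorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Critical points of eigenfunctions]{Counting critical points by polynomial approximation and application to a problem on Laplace eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Courant's theorem bounds the number of nodal domains of the $k$-th Laplace eigenfunction linearly in $k$. For arbitrary smooth metrics no such bound holds for the number of critical points, and for generic metrics Uhlenbeck's theorem gives only finiteness.

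We prove that, for almost every real-analytic metric on a closed manifold, the $k$-th eigenfunction has at most $Ck$ critical points. The total Betti number of each of its level sets, including the nodal set, is then also at most $Ck$. The proof truncates Taylor series and applies Warren's theorem, which counts all critical points that are no more than exponentially degenerate. A quantitative form of Uhlenbeck's theorem shows that almost surely there are no others.

\medskip\noindent\textsc{R\'esum\'e.}
On montre que, pour presque toute m\'etrique analytique r\'eelle sur une vari\'et\'e compacte sans bord, la $k$-i\`eme fonction propre du laplacien poss\`ede au plus $Ck$ points critiques. La somme des nombres de Betti de chacun de ses ensembles de niveau admet une borne du m\^eme ordre.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the topological complexity of Laplace eigenfunctions. Let $M$ be a closed connected real-analytic manifold of dimension $d\ge2$. For a Riemannian metric $g$, let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta_g$, let $(\varphi_k)$ be an orthonormal basis of real eigenfunctions, and put
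$$N_k(g)=\#\{x\in M:\ d\varphi_k(x)=0\}.$$
By Weyl's law $\varphi_k$ oscillates at the scale $k^{-1/d}$. One therefore expects $N_k(g)=O(k)$.

The model for such a bound is Courant's theorem: $\varphi_k$ has at most $k+1$ nodal domains. The behaviour of $N_k$ as $k$ grows is the subject of a question of Yau~\cite{yau}, and Arnold~\cite{arnold} asked for analogues of Courant's theorem for finer topological invariants.

For arbitrary metrics the known answers are negative. Jakobson and Nadirashvili~\cite{jn} showed that $N_k$ need not tend to infinity. Enciso and Peralta-Salas~\cite{eps} showed that in dimension at least three $N_1$ can be made as large as desired. Buhovsky, Logunov and Sodin~\cite{bls} constructed a smooth metric on the two-torus for which infinitely many eigenfunctions have infinitely many isolated critical points. They also obtained level sets with infinitely many components; see~\cite{bch} for related examples.

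The positive results are of three kinds.
\begin{itemize}
\item Uhlenbeck~\cite{uhlenbeck} proved that for a residual set of metrics the spectrum is simple and the nonconstant eigenfunctions are Morse. Then $N_k$ is finite, but the proof gives no estimate.
\item Bounds of Courant type hold if small oscillations are discarded. This was shown for extrema on surfaces by Polterovich and Sodin~\cite{ps}, and for all Betti numbers by Buhovsky, Payette, I.~Polterovich, L.~Polterovich, Shelukhin and Stojisavljevi\'c~\cite{coarse}. Lin and Liu~\cite{linliu} studied level sets of solutions of elliptic equations by a quantitative Morse lemma.
\item For random linear combinations of the first $k$ eigenfunctions, the expected number of critical points is of order $k$ (Nicolaescu~\cite{nicolaescu}). The expected Betti numbers of the nodal set are $O(k)$ (Gayet and Welschinger~\cite{gw}).
\end{itemize}
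This leaves open the problem of bounding $N_k$ itself when the metric is analytic or typical. To our knowledge no rate of growth, not even an exponential one, was known for a residual or a prevalent set of metrics. We prove the expected bound for almost every analytic metric.
\bigskip

The starting point is an idea from approximation theory. Irigoyen~\cite{irigoyen} bounds the approximating power of an entire family of exponential type by truncating its Taylor series and applying Warren's count~\cite{warren} to the resulting polynomials. That count ignores the size of the coefficients. Exponentially large bounds therefore cost only a polynomial degree.

The same mechanism handles exponentially small margins. At a critical point $x$ of a function $u$, let $\mu(u,x)$ be the least absolute value of an eigenvalue of the Hessian, with respect to a fixed metric. In part~\ref{count} we prove:

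\begin{pretheorem}
Let $R\ge e$. If $u$ has analytic norm at most $R^A$ on $M$, then it has at most $C(\ln R)^d$ critical points with $\mu(u,x)\ge R^{-A}$.
\end{pretheorem}

For $u=\varphi_k$ one can take $R=\exp(k^{1/d})$, and the bound becomes $Ck$. It remains to exclude critical points that are more degenerate than this. We shall see that this cannot be done for every metric.

In part~\ref{uhl} we define a Gaussian random analytic symmetric $2$-tensor $h$, whose law depends only on an embedding of $M$. We say that a property holds for \emph{almost every analytic metric} if, for every analytic symmetric tensor $g_*$, almost surely $g_*+h$ either has the property or is not positive definite. This is prevalence in the sense of Hunt, Sauer and Yorke~\cite{hsy}. Most of the work lies in the following form of Uhlenbeck's theorem.

\begin{pretheorem}\label{pre2}
For almost every analytic metric $g$ there is $C(g)$ such that, for all $k\ge1$ and all critical points $x$ of $\varphi_k$,
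$$\lambda_{k+1}-\lambda_k\ge e^{-C(g)k^{1/d}},\qquad \mu(\varphi_k,x)\ge e^{-C(g)k^{1/d}}.$$
\end{pretheorem}

The two statements match in scale, and in part~\ref{appl} they give the main result. We write $\beta(X)$ for the sum of the Betti numbers of $X$ over a field.

\begin{pretheorem}\label{pre3}
For almost every analytic metric $g$ there is $C(g)$ such that, for all $k\ge1$ and $c\in\R$,
$$N_k(g)\le C(g)\,k,\qquad \beta(\{\varphi_k=c\})+\beta(\{\varphi_k\ne c\})\le C(g)\,k.$$
\end{pretheorem}

We also obtain a tail estimate for the constant. The order $k$ is that of Courant's theorem, and it is attained on flat tori. We do not decide whether the isolated critical points obey such a bound for \emph{every} analytic metric. This and other limits of the method are discussed in the last part.

\section{Acknowledgements}

Besides~\cite{irigoyen}, the proof borrows the following ideas. That eigenfunctions of an analytic metric behave like polynomials of degree $\sqrt\lambda$ is due to Donnelly and Fefferman~\cite{df}. Counting nondegenerate solutions through Taylor polynomials, and the quantitative Sard theorem, are due to Yomdin~\cite{yomdin}. Deducing a count from an almost sure rate of nondegeneracy is the scheme of Kaloshin and Hunt~\cite{kh} for periodic points. Transversality by a Green function and unique continuation is Uhlenbeck's argument. The use of harmonic extensions follows Jerison and Lebeau~\cite{jl}.

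\section{Analytic approximation}\label{count}

\subsection{Statement and proof of the theorem}

Fix an analytic embedding $M\subset\R^N$, with coordinate functions $y_1,\dots,y_N$ and induced metric $g_0$. Lengths, volumes and $\mu(u,x)$ refer to $g_0$ unless another metric is indicated. Fix a finite analytic atlas whose charts extend analytically beyond their closures, and use product charts on $M\times\R$. For a compact set $X$ and $\rho>0$ put
$$\|u\|_{X,\rho}=\sup\frac{\rho^{|\alpha|}}{\alpha!}\,|\partial^\alpha u(y)|,$$
where the supremum is over charts, multi-indices $\alpha$ and points $y\in X$.

The letters $C,c$ denote positive constants that may change from line to line. They depend on $M$, on the constants in the hypotheses, and later on $g_*$ and $b$. They never depend on $k$, on $R$, or on the point or metric under consideration. We always have $R\ge e$, so constant factors can be absorbed into $R^C$. We write $\|u\|_X\le B$ when $\|u\|_{X,\rho}\le B$ for some $\rho\ge c$.

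\begin{theorem}\label{th1}
Let $A,\rho>0$. There is $C$ such that every real function $u$ with $\|u\|_{M,\rho}\le R^A$ has at most $C(\ln R)^d$ critical points $x$ with $\mu(u,x)\ge R^{-A}$.
\end{theorem}

\begin{proof}
We use the following case of~\cite[Theorem 2]{warren}: if $Q$ is a real polynomial of degree at most $n$ on $\R^d$, then $\{Q\ne0\}$ has at most $6(2n)^d$ connected components.

Cover $M$ by a bounded number of coordinate balls $B(z_0,r_0)$, with $r_0$ small in terms of $\rho$ and the atlas. The Taylor polynomial $P$ of $u$ of degree $n$ at $z_0$ then satisfies
$$|\nabla u-\nabla P|\le CR^A2^{-n}\quad\text{on }B(z_0,2r_0).$$
Let $Y$ be the set of critical points in $B(z_0,r_0)$ with $\mu\ge R^{-A}$. The third derivatives of $u$ are at most $CR^A$. Hence there are $\kappa=cR^{-A}$ and $r=cR^{-2A}\le r_0/2$ such that
$$|\nabla u(z+\zeta)|\ge\kappa|\zeta|\qquad(z\in Y,\ |\zeta|\le2r).$$
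In particular the closed balls of radius $r$ centred on $Y$ are disjoint.

Choose $n\le C\ln R$ so that $|\nabla u-\nabla P|<\kappa r/2$ on $B(z_0,2r_0)$. The polynomial
$$Q=|\nabla P|^2-(\kappa r/2)^2$$
is negative at each $z\in Y$ and positive on the sphere $\partial B(z,r)$. Each of these balls therefore contains a component of $\{Q\ne0\}$. Thus $\#Y\le6(4n)^d$.
\end{proof}

\subsection{Some derived results}

We need three classical facts. In the first two, $L$ is a linear second order elliptic operator whose coefficients have analytic norm at most $C$ and whose ellipticity constant is at least $c$. A \emph{ball} $D\subset M$ is a small closed geodesic ball of radius at least $c$, and $2D$, $3D$ are the concentric dilates.

\begin{itemize}
\item[(A)] \emph{Analytic regularity}~\cite{mn,hormander}. Suppose that a distribution $u$ satisfies $Lu=0$ on an open set $\Omega$, and that $X\subset\Omega$ is compact and at distance at least $c$ from $\partial\Omega$. For each fixed $m$, we have $\|u\|_X\le C\|u\|_{H^{-m}(\Omega)}$.
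\item[(B)] \emph{Cauchy--Kovalevskaya}~\cite{hormander}. Prescribe Cauchy data of analytic norm at most $B$ on a coordinate hyperplane, within distance $c$ of a point. Then $Lu=0$ has a unique analytic solution with these data on a neighbourhood of the point whose size is independent of $B$. Its analytic norm is at most $CB$.
\item[(C)] \emph{Propagation of smallness}~\cite{vessella,ae}. Let $X$ be $M$, a ball $D$, or $D\times[0,2]$. If $\|u\|_X\le B$ and $E\subset X$ has measure at least $c$, then
$$\sup_X|u|\le CB^{1-\theta}\big(\sup_E|u|\big)^\theta$$
for a constant $\theta\in(0,1)$.
\end{itemize}
The references state (C) for a Euclidean ball. The form above follows by a chain of balls.

\begin{lemma}\label{lem1}
Let $D$ be a ball.
\begin{enumerate}
\item Let $X$ be $M$ or $D$. If $\|u\|_X\le R^A$ and $\sup_X|u|\ge R^{-A}$, then $|u|\ge R^{-C}$ on at least two thirds of $D$.
\item Let $g\ge cg_0$ have analytic norm at most $C$. Let $\varphi$ be a normalized eigenfunction of $g$ with eigenvalue $\lambda\le A(\ln R)^2$. Then $\|\varphi\|_M\le R^C$, and $|\varphi|\ge R^{-C}$ on at least two thirds of $D$.
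\end{enumerate}
\end{lemma}

\begin{proof}
If $E=\{y\in D:|u(y)|<R^{-C_1}\}$ fills a third of $D$, then (C) gives $R^{-A}\le CR^{A-\theta C_1}$. This is false for large $C_1$, which proves (1).

For (2), the function $e^{s\sqrt\lambda}\varphi(y)$ is annihilated by $\Delta_g+\partial_s^2$ on $M\times\R$. So (A) gives $\|\varphi\|_M\le R^C$. Since $\sup|\varphi|\ge c$, part (1) applies.
\end{proof}

By the min-max principle and Weyl's law for $g_0$,
\begin{equation}\label{weyl}
ck^{2/d}\le\lambda_k(g)\le Ck^{2/d}\qquad(k\ge1,\ cg_0\le g\le Cg_0).
\end{equation}
Theorem~\ref{th1} and Lemma~\ref{lem1} now give the following.

\begin{corollary}\label{cor1}
Let $g$ be as in Lemma~\ref{lem1}, let $k\ge1$ and let $R\ge\exp(k^{1/d})$. Then $\varphi_k$ has at most $C(\ln R)^d$ critical points with $\mu\ge R^{-A}$.
\end{corollary}

\begin{example}
On the flat torus $(\R/2\pi\mathbb Z)^d$, the function $\sum_p\cos nx_p$ is an eigenfunction whose index $k$ is of order $n^d$. It has $(2n)^d$ critical points, all with $\mu\ge c$. The order in Corollary~\ref{cor1} is thus attained.
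\end{example}

\begin{example}\label{ex2}
The condition on $\mu$ cannot be dropped. On $(\R/2\pi\mathbb Z)^2$ let $\varepsilon=e^{-n^2}$ and
$$\varphi=\cos x+\varepsilon\cos^3x\,\cos ny,\qquad
f=\frac{1+\varepsilon\big((9+n^2)\cos^2x-6\big)\cos ny}{1+\varepsilon\cos^2x\,\cos ny}.$$
Then $\varphi$ is an eigenfunction of the metric $f\,(dx^2+dy^2)$ with eigenvalue $1$. As $n\to\infty$ this metric tends to the flat one in analytic norm, so the index of $\varphi$ is eventually at most $4$. Yet $\varphi$ has the $2n$ nondegenerate critical points $(0,\pi j/n)$.
\end{example}

\section{Uhlenbeck's theorem with exponential estimates}\label{uhl}

\subsection{Statement and some reminders}

Let $(e_j)$ be a real orthonormal basis of $L^2(M,g_0)$ with $-\Delta_{g_0}e_j=\nu_j^2e_j$ and $\nu_j\ge0$. Recall that
$$\#\{j:\nu_j\le\nu\}\le C(1+\nu)^d,\qquad \|e_j\|_\infty\le C(1+\nu_j)^d.$$
Write $\odot$ for the symmetrized tensor product. List the tensors
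$$e^{-\nu_j}e_j\;dy_p\odot dy_q\qquad(1\le p\le q\le N)$$
as $h_1,h_2,\dots$, in order of nondecreasing $\nu_j$. Let $t=(t_i)$ be a sequence of independent standard Gaussian variables. Fix an analytic symmetric tensor $g_*$ and put
$$h(t)=\sum_it_ih_i,\qquad g(t)=g_*+h(t).$$
For $b\ge1$ define
$$\T_b=\{t:\ |t_i|\le bi\text{ for all }i,\ \ g(t)\ge b^{-1}g_0\}.$$
This set is convex, and compact in the product topology. Almost every $t$ for which $g(t)$ is positive definite lies in some $\T_b$.

The coefficient of $dy_p\odot dy_q$ in $h(t)$ is the value at $s=1$ of a harmonic function $\sum_j t_{i(j,p,q)}e^{-s\nu_j}e_j$ on $M\times(0,\infty)$. By (A), the tensors $h_i$ and the metrics $g(t)$ with $t\in\T_b$ therefore have analytic norm at most $C$.

Put $\delta_k=\min(\lambda_k-\lambda_{k-1},\lambda_{k+1}-\lambda_k)$.

\begin{theorem}\label{th2}
Given $g_*$ and $b$, there is $C$ with the following property. Let $k\ge1$ and $R\ge\exp(k^{1/d})$. Outside a set of probability at most $1/R$, every $t\in\T_b$ satisfies
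$$\delta_k\ge R^{-C}\quad\text{and}\quad\mu(\varphi_k,x)\ge R^{-C}\ \text{ at every critical point $x$ of }\varphi_k.$$
\end{theorem}

For the rest of this part we fix $g_*,b,k,R$ and put $\Lambda=\ln R$. Thus $k\le\Lambda^d$ and $\lambda_{k+1}\le C\Lambda^2$.

We recall the first variation formula. Let
$$\E_g(u,w)=\int\langle du,dw\rangle_g\,dv_g,\qquad \I_g(u,w)=\int uw\,dv_g.$$
A prime will denote the derivative at $\tau=0$ along $g+\tau h$. For fixed $\lambda$,
\begin{equation}\label{var}
(\E'-\lambda\I')(u,w)=-\B_\lambda(h;u,w),\qquad
\B_\lambda(h;u,w):=\int\langle h,T\rangle_g\,dv_g,
\end{equation}
where
$$T=du\odot dw-\tfrac12\big(\langle du,dw\rangle_g-\lambda uw\big)g.$$
If $u$ and $h$ are smooth, $\B_\lambda(h;u,w)$ is defined for every distribution $w$.

The trace-free part of $T$ has squared norm
$$\tfrac12|du|_g^2|dw|_g^2+\big(\tfrac12-\tfrac1d\big)\langle du,dw\rangle_g^2,$$
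so $|du|_g|dw|_g\le\sqrt2\,|T|_g$. Its trace is $(1-\frac d2)\langle du,dw\rangle_g+\frac d2\lambda uw$. Together these give the pointwise inequality
\begin{equation}\label{point}
\lambda|uw|\le3|T|_g .
\end{equation}

\subsection{Construction of effective perturbations}

The first lemma says that a distribution which is analytic and not too small on a ball is detected by frequencies of order $\Lambda$. The Sobolev order $m$ is a fixed constant.

\begin{lemma}\label{test}
Let $S$ be a distribution on $M$ and $D$ a ball, with
$$\|S\|_{H^{-m}(M)}\le R^A,\qquad\|S\|_{2D}\le R^A,\qquad\sup_D|S|\ge R^{-A}.$$
Then $|\langle S,e_j\rangle|\ge R^{-C}$ for some $j$ with $\nu_j\le C\Lambda$.
\end{lemma}

\begin{proof}
The function
$$U(y,s)=\sum_je^{-s\nu_j}\langle S,e_j\rangle e_j(y)$$
is harmonic on $M\times(0,\infty)$. It has boundary value $S$, and $\|U(\cdot,s)\|_{H^{-m}}\le R^C$ for all $s\ge0$.

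By (B) there is a harmonic function $U_1$ on $\frac32D\times(-\eta,\eta)$, with $\eta\ge c$, which has Cauchy data $(S,0)$ and analytic norm at most $R^C$. There $U-U_1$ has zero boundary value, so its odd extension in $s$ is a harmonic distribution. We apply (A) to this extension near $s=0$, and to $U$ for $s\ge\eta/2$. This gives $\|U\|_{D\times[0,2]}\le R^C$.

Since $\sup_D|U(\cdot,0)|\ge R^{-A}$, fact (C) with $E=D\times[1,2]$ yields
$$\sup_{D\times[1,2]}|U|\ge R^{-C_1}.$$
We have $|\langle S,e_j\rangle|\le R^C(1+\nu_j)^m$. For $s\ge1$, the terms of $U$ with $\nu_j>C_2\Lambda$ therefore contribute at most $R^{C-C_2/2}$. This is less than $\frac12R^{-C_1}$ if $C_2$ is large. The remaining terms number at most $C\Lambda^d$, and one of them gives the claim.
\end{proof}

\begin{proposition}\label{couple}
Let $g=g(t)$ with $t\in\T_b$, and let $A^{-1}\le\lambda\le A\Lambda^2$. Let $\varphi$ be a normalized eigenfunction of $g$ with eigenvalue at most $A\Lambda^2$. Let $w$ be a distribution satisfying the three hypotheses made on $S$ in Lemma~\ref{test}. Then
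$$|\B_\lambda(h_i;\varphi,w)|\ge R^{-C}\quad\text{for some }i\le C\Lambda^d.$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem1}, each of $|\varphi|$ and $|w|$ is at least $R^{-C}$ on two thirds of $D$. So $|\varphi w|\ge R^{-C}$ at some point of $D$. By~\eqref{point}, the tensor $T$ of the pair $(\varphi,w)$ has norm at least $R^{-C}$ there.

The forms $dy_p$ span $T^*M$. Hence for some $p\le q$ the distribution
$$S=\langle dy_p\odot dy_q,T\rangle_g\,\frac{dv_g}{dv_{g_0}}$$
satisfies $\sup_D|S|\ge R^{-C}$. Also $\|S\|_{H^{-m-1}}\le R^C$ and $\|S\|_{2D}\le R^C$. Take $j$ from Lemma~\ref{test}, and let $h_i=e^{-\nu_j}e_j\,dy_p\odot dy_q$. Then $i\le C\Lambda^d$ and
$$|\B_\lambda(h_i;\varphi,w)|=e^{-\nu_j}|\langle S,e_j\rangle|\ge R^{-C}.\qedhere$$
\end{proof}

Suppose that $\lambda_k$ is simple. Write $\dot\varphi_h$ for the derivative of $\varphi_k$ along $g+\tau h$. A change of normalization adds a multiple of $\varphi_k$ to $\dot\varphi_h$. So $d\dot\varphi_h(x)$ is well defined at a critical point $x$ of $\varphi_k$.

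\begin{proposition}\label{move}
Let $t\in\T_b$ with $\delta_k\ge R^{-A}$. Let $x$ be a critical point of $\varphi_k$, and let $v\in T_xM$ be a unit vector. Then
$$|d\dot\varphi_{h_i}(x)v|\ge R^{-C}\quad\text{for some }i\le C\Lambda^d.$$
\end{proposition}

\begin{proof}
Write $\varphi=\varphi_k$ and $\lambda=\lambda_k$, and pair distributions with functions by means of $dv_g$. Let $\vartheta$ be the distribution $u\mapsto du(x)v$. It has norm at most $C$ in $H^{-m}$ for $m=d+2$, and $\langle\vartheta,\varphi\rangle=0$. Put
$$G=\sum_{l\ne k}\frac{d\varphi_l(x)v}{\lambda_l-\lambda}\,\varphi_l .$$
Then
$$(-\Delta_g-\lambda)G=\vartheta,\qquad\langle G,\varphi\rangle=0,\qquad\|G\|_{H^{-m}}\le R^C.$$
Differentiating the eigenvalue equation and using~\eqref{var}, we get
$$(\E_g-\lambda\I_g)(\dot\varphi_h,w)=\B_\lambda(h;\varphi,w)+\dot\lambda\,\I_g(\varphi,w)$$
for smooth $w$, and by continuity for every distribution $w$. Taking $w=G$ gives
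\begin{equation}\label{green}
d\dot\varphi_h(x)v=\B_\lambda(h;\varphi,G).
\end{equation}

It remains to find a ball on which $G$ is not too small. By an affine change of a chart, choose coordinates $z$ centred at $x$ with $\partial_{z_1}=v$ at $x$. Use (B) to solve $(\Delta_g+\partial_s^2)W=0$ with data
$$W=0,\qquad\partial_{z_1}W=e^{s\sqrt\lambda}\qquad\text{on }\{z_1=0\}.$$
These data have analytic norm at most $R^C$. Uniqueness and invariance under translations in $s$ give $W=e^{s\sqrt\lambda}u(z)$. Thus there is $r\ge c$ such that, on $\{|z|\le2r\}$,
$$(\Delta_g+\lambda)u=0,\qquad du(x)v=1,\qquad\|u\|_{C^2}\le R^C.$$
Let $\chi$ be a cutoff equal to $1$ on $\{|z|\le r\}$ and supported in $\{|z|<2r\}$. Since $G$ is smooth away from $x$,
$$1=\langle\vartheta,\chi u\rangle=-\langle G,(\Delta_g+\lambda)(\chi u)\rangle\le R^C\sup_{r\le|z|\le2r}|G|.$$

Let $D$ be a ball centred at a point where this supremum is attained, small enough that $3D$ avoids $x$. Then $\sup_D|G|\ge R^{-C}$. Applying (A) to $e^{s\sqrt\lambda}G$ on $3D\times(-1,1)$ gives $\|G\|_{2D}\le R^C$. Proposition~\ref{couple} with $w=G$ and formula~\eqref{green} complete the proof.
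\end{proof}

\subsection{An estimate of the gaps between eigenvalues}

\begin{proposition}\label{gap}
For every $\delta>0$, we have $\Prob\{t\in\T_b:\ \delta_k\le\delta\}\le R^C\delta$.
\end{proposition}

\begin{proof}
Since $\lambda_1-\lambda_0\ge c$, it is enough to treat $\lambda_{k+1}-\lambda_k$ for $k\ge1$. The idea is that $\Sigma=\lambda_0+\dots+\lambda_k$ is semiconcave along lines, and that it bends sharply where this gap is small.

For a subspace $V\subset H^1(M)$ of dimension $k+1$, let $\Theta_V(g)$ be the trace of $\E_g|_V$ with respect to $\I_g|_V$. By Ky Fan's principle, $\Sigma(g)=\min_V\Theta_V(g)$.

Fix $i\le C\Lambda^d$ and all coordinates of $t$ except $t_i=\tau$. The values of $\tau$ for which $t\in\T_b$ form an interval $I\subset[-bi,bi]$. Choose $\tau_0\ge c$ so that the metrics stay between $cg_0$ and $Cg_0$ within distance $2\tau_0$ of $I$. Let $I'$ be the $\tau_0$-neighbourhood of $I$.

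The first two derivatives in $\tau$ of the quadratic forms $\E$ and $\I$ are bounded by $C\E$ and $C\I$ respectively. Suppose that $\E\le C\Lambda^2\I$ on $V$ at some point of $I'$. Then within distance $\tau_0$ of this point,
$$|\Theta_V'|,\ |\Theta_V''|\le P:=Ck\Lambda^2 .$$
At each point of $I'$, the function $\Sigma$ is touched from above by such a $\Theta_V$. Hence
$$f(\tau)=\Sigma(\tau)-\tfrac12P\tau^2$$
is concave on $I'$, with slopes at most $R^C$ in absolute value. For $0<\eta\le\tau_0$, the quantity $\omega(\tau)=2f(\tau)-f(\tau+\eta)-f(\tau-\eta)$ is therefore nonnegative on $I$, and
\begin{equation}\label{bend}
\int_I\omega(\tau)\,d\tau\le R^C\eta^2 .
\end{equation}

Now let $t\in\T_b$ satisfy $\lambda_{k+1}-\lambda_k\le\delta$, and put $\bar\lambda=\frac12(\lambda_k+\lambda_{k+1})$. By Lemma~\ref{lem1} and Proposition~\ref{couple}, there is $i\le C\Lambda^d$ such that
$$q=\B_{\bar\lambda}(h_i;\varphi_k,\varphi_{k+1})\quad\text{satisfies}\quad|q|\ge\sigma:=R^{-C_1}.$$
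Let $V_\pm$ be spanned by $\varphi_0,\dots,\varphi_{k-1}$ and $(\varphi_k\pm\varphi_{k+1})/\sqrt2$. This basis is orthonormal for $\I$ and diagonalizes $\E$. So at $\tau=t_i$, formula~\eqref{var} gives
$$\Theta_{V_\pm}\le\Sigma+\tfrac12\delta,\qquad\Theta_{V_\pm}'=a\mp q,$$
with $a$ independent of the sign. Use the subspace of slope $a-|q|$ at $\tau+\eta$, and the other one at $\tau-\eta$. We obtain
$$\Sigma(\tau+\eta)+\Sigma(\tau-\eta)-2\Sigma(\tau)\le\delta-2\eta\sigma+P\eta^2 .$$

We may assume that $\delta\le\sigma\tau_0$, since otherwise the claim is trivial. Taking $\eta=\delta/\sigma$, we get $\omega(\tau)\ge\delta$. By~\eqref{bend}, on each line in direction $i$ this inequality holds on a set of length at most $R^C\delta/\sigma^2$. The Gaussian density is at most $1$. Fubini's theorem and a sum over $i$ finish the proof.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{th2}]
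By Proposition~\ref{gap}, choose $A$ so that $\delta_k<R^{-A}$ on a subset of $\T_b$ of probability at most $1/(2R)$. For $\delta>0$, let $Z$ be the set of pairs $(t,x)\in\T_b\times M$ such that
$$\delta_k\ge R^{-A},\qquad d\varphi_k(x)=0,\qquad\mu(\varphi_k,x)\le\delta.$$
This set is compact. It suffices to show that its projection to $\T_b$ has probability at most $R^C\delta$, and then to take $\delta=R^{-C-2}$.

\emph{Reduction to $d$ parameters.} Let $(t,x)\in Z$, and write covectors at $x$ in an orthonormal frame. By Proposition~\ref{move}, the matrix with $d$ rows whose columns are the $d\dot\varphi_{h_i}(x)$, $i\le C\Lambda^d$, has least singular value at least $R^{-C}$. By the Cauchy--Binet formula there is a set $J$ of $d$ of these indices with
\begin{equation}\label{minor}
\big|\det\big(d\dot\varphi_{h_i}(x)\big)_{i\in J}\big|\ge R^{-C_1}.
\end{equation}
There are at most $R^C$ choices of $J$. Fix $J$ and all the $t_i$ with $i\notin J$, and put $\tau=(t_i)_{i\in J}$. The variable $\tau$ ranges in a cube of side at most $R^C$ in $\R^d$. Let $Z'$ be the set of pairs $(\tau,x)$ that come from $Z$ and satisfy~\eqref{minor}. By Fubini's theorem, it is enough to bound the Lebesgue measure of the projection of $Z'$ to $\R^d$ by $R^C\delta$.

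\emph{Dependence on the parameters.} Let $(\tau^0,x^0)\in Z'$, with metric $g^0$ and $k$-th eigenpair $(\lambda,\varphi)$. Take $m=d+2$, so that $H^{m+2}\subset C^3$. Consider the map
$$(\tau,\lambda',u)\longmapsto\big(\Delta_{g(\tau)}u+\lambda'u,\ \I_{g^0}(u,\varphi)-1\big)$$
from $\R^d\times\R\times H^{m+2}$ to $H^m\times\R$. Within distance $c$ of its zero $(\tau^0,\lambda,\varphi)$, its derivatives of order at most two are bounded by $R^C$. Since $\delta_k\ge R^{-A}$, its partial derivative in $(\lambda',u)$ at this zero has an inverse of norm at most $R^C$.

The implicit function theorem gives an eigenpair $(\lambda'(\tau),u(\tau))$ for $|\tau-\tau^0|\le R^{-C}$, with derivatives of order at most two bounded by $R^C$. By the min-max principle, each eigenvalue of $g(\tau)$ differs from that of $g^0$ by a factor $1+O(|\tau-\tau^0|)$. After increasing $C$, the eigenvalue $\lambda'(\tau)$ is therefore the $k$-th one, and it is simple. Moreover $u(\tau)$ is a multiple of $\varphi_k$ by a factor of absolute value between $\frac12$ and $2$.

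\emph{The area formula.} In a chart around $x^0$ put $F(\tau,x)=\nabla_xu(\tau)(x)$. This map has $C^2$ norm at most $R^C$. By~\eqref{minor}, $\partial_\tau F(\tau^0,x^0)$ has an inverse of norm at most $R^C$. We apply the implicit function theorem again. There is a constant $C_2$ such that the zeros of $F$ within distance $R^{-C_2}$ of $(\tau^0,x^0)$ lie on a $C^1$ graph $\tau=\psi(x)$, and on this graph
$$D\psi=-(\partial_\tau F)^{-1}\partial_xF,\qquad\|(\partial_\tau F)^{-1}\|\le R^C.$$
At a point of $Z'$, the matrix $\partial_xF$ has one singular value at most $C\delta$, and the others are at most $R^C$. So $|\det D\psi|\le R^C\delta$ there. By the area formula, the part of $Z'$ within distance $R^{-C_2}$ of $(\tau^0,x^0)$ projects to a set of measure at most $R^C\delta$.

Finally, $Z'$ lies in a space of dimension $2d$ and has diameter at most $R^C$. It is therefore covered by at most $R^C$ such neighbourhoods, centred at points of $Z'$. This proves the required bound.
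\end{proof}

\section{Application to the problem of critical points}\label{appl}

\subsection{The linear bound}

\begin{theorem}\label{th3}
Given $g_*$ and $b$, there is $C$ such that the following holds for every $\ell\ge0$. Outside a set of probability at most $Ce^{-\ell}$, each $t\in\T_b$ gives a metric with simple spectrum, all of whose nonconstant eigenfunctions are Morse, and
$$N_k(g(t))\le C\,(k+\ell^{\,d})\qquad\text{for all }k\ge1.$$
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th2} to each $k$ with $R=R_k=\exp(k^{1/d}+\ell)$. The exceptional sets have total probability at most $\sum_kR_k^{-1}\le Ce^{-\ell}$. Outside them, $\delta_k\ge R_k^{-C}$, and every critical point of $\varphi_k$ has $\mu\ge R_k^{-C}$. Corollary~\ref{cor1} then gives
$$N_k\le C(\ln R_k)^d\le C(k+\ell^{\,d}).\qedhere$$
\end{proof}

Let $\ell$ and then $b$ tend to infinity through the integers. Almost every $t$ with $g(t)$ positive definite lies in some $\T_b$ and avoids the exceptional sets for some $\ell$. This proves Theorem~\ref{pre2} and the first inequality of Theorem~\ref{pre3}.

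\subsection{Other applications}

The second inequality of Theorem~\ref{pre3} follows from the next statement.

\begin{corollary}
If $\varphi_k$ is an analytic Morse function, then for every $c\in\R$,
$$\beta(\{\varphi_k\ne c\})\le N_k,\qquad\beta(\{\varphi_k=c\})\le3N_k .$$
\end{corollary}

\begin{proof}
By the Morse inequalities, $\beta(\{\varphi_k<c\})$ and $\beta(\{\varphi_k>c\})$ are at most the numbers of critical points in these two sets. This gives the first bound.

Likewise each of $\beta(\{\varphi_k\le c\})$, $\beta(\{\varphi_k\ge c\})$ and $\beta(M)$ is at most $N_k$. The two closed sets are semianalytic, so they are subcomplexes of a triangulation of $M$. Their Mayer--Vietoris sequence gives the second bound.
\end{proof}

\begin{corollary}
The metrics satisfying the conclusions of Theorem~\ref{pre3} are dense in the $C^\infty$ topology.
\end{corollary}

\begin{proof}
Analytic metrics are dense, so let $g_*$ be one. Apply Theorem~\ref{pre3} with $ng_*$ in place of $g_*$, for all integers $n\ge1$. Multiplying a metric by a constant does not change its eigenspaces. So almost surely the metrics $g_*+h/n$ satisfy the conclusions for all large $n$, and they converge to $g_*$.
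\end{proof}

\begin{remark}
On a surface, the theorems also hold within each analytic conformal class. Take a metric $g_*$ and $h_i=e^{-\nu_i}e_i\,g_*$. For $d=2$ the trace of $T$ is $\lambda uw$. So the proof of Proposition~\ref{couple} works with the single distribution $S=\langle g_*,T\rangle_g\,dv_g/dv_{g_0}$, and the rest of the argument is unchanged.
\end{remark}

\section{Other methods}

One could try to count the critical points directly from Theorem~\ref{th2}. They are separated by a distance $R^{-C}$, so a volume comparison applies, but it gives only $N_k\le\exp(Ck^{1/d})$. Approximation by polynomials of a fixed degree still costs a power of $R$. Letting the degree grow like $\ln R$, as in~\cite{irigoyen}, is what turns this power into $(\ln R)^d$. It also allows us to lose arbitrary fixed powers of $R$ throughout part~\ref{uhl}.

Three questions remain. The first is whether the number of isolated critical points of $\varphi_k$ is $O(k)$ for every fixed analytic metric. By Example~\ref{ex2}, the constant could not depend only on the analytic norm and the ellipticity of the metric. By Corollary~\ref{cor1}, the number of critical points with $\mu\ge\exp(-Ak^{1/d})$ is $O(k)$ for every $A$, so a counterexample would have to consist of more degenerate points.

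The second is whether a polynomial bound holds for prevalent smooth metrics. There the exponential accuracy of Taylor truncation is no longer available.

The third is whether $N_k$ is actually of order $k$ along a subsequence for almost every analytic metric. Our method gives only upper bounds.

\end{document}
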